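\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,enumerate}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cB}{\overline{B}}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmi}{Theorem I}
\newtheorem*{thmii}{Theorem II}
\newtheorem*{thmiii}{Theorem III}
\newtheorem*{lemi}{Lemma I}
\newtheorem*{cori}{Corollary I}
\newtheorem*{corii}{Corollary II}
\newtheorem*{coriii}{Corollary III}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Gauge functions and harmonic measure]{Gauge functions and absolute continuity of harmonic measure}
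\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega$ be the harmonic measure of an arbitrary domain in $\bR^{d+1}$, $d\geq 2$, and let $\alpha>d$. We prove that the $\alpha$-Riesz potential of $\omega$ is finite at almost every point where its upper $\alpha$-density is finite. In particular, $\omega$ and $\cH^{\alpha}$ are never mutually absolutely continuous on a set of positive measure. The last conclusion holds for every gauge $h$ such that $h(r)/r^{d}$ tends to zero monotonically, and we show that it can fail without monotonicity. We also construct Cantor sets whose harmonic measure is comparable to a prescribed Hausdorff measure, including Ahlfors regular ones of every dimension in $(d-1,d)$. Among the gauges with $h(r)/r^{d}$ monotone, this identifies exactly those for which mutual absolute continuity can occur.
\end{abstract}

\maketitle
\tableofcontents

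\section{Introduction}

The subject of this paper is the following question: which Hausdorff measures can be mutually absolutely continuous with the harmonic measure $\omega_{\Omega}$ of a domain $\Omega\subseteq\bR^{d+1}$ on a set of positive measure? For $\cH^{d}$ this happens on any smooth boundary, and it forces the set to be rectifiable \cite{AHM}. In the plane, Wolff \cite{Wol93}, following Makarov \cite{Mak85} and Jones and Wolff \cite{JW88}, showed that harmonic measure is carried by a set of $\sigma$-finite length. This excludes every Hausdorff measure that vanishes on lines. We assume from now on that $d\geq 2$. No such argument is then available, since harmonic measure can have dimension larger than $d$ \cite{Wol95,LVV05}. How much larger is still unknown; see \cite{BJ26} for recent bounds.

Azzam and Mourgoglou \cite{AM18} considered uniform domains. They proved that if the upper $\alpha$-density of $\omega_\Omega$ is positive and finite on a set of positive harmonic measure, and the points of this set satisfy a nondegeneracy condition, then $\alpha\leq d$. They asked whether the two geometric hypotheses could be relaxed. Tolsa \cite{Tol21} removed uniformity, assuming a capacity density condition on the set, and left open whether that condition is needed. More recently, Lloret and Tolsa \cite{LT26} showed, for any open set with compact boundary, that $r\mapsto\omega_{\Omega}(B(\xi,r))/r^{d}$ fails to be almost monotone at almost every point where its lower limit is zero. This rules out two-sided bounds $\omega_{\Omega}(B(\xi,r))\sim r^{\alpha}$ with $\alpha>d$. It does not settle the question, because mutual absolute continuity controls only the upper density. For the measures $\cH^\alpha$, our results give the complete answer.

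\begin{cori}
Let $\Omega\subseteq\bR^{d+1}$ be any domain and $E$ a Borel set with $\omega_{\Omega}(E)>0$ and $\omega_{\Omega}|_{E}\ll\cH^{\alpha}|_{E}\ll\omega_{\Omega}|_{E}$. Then $d-1<\alpha\leq d$. Every $\alpha$ in this range occurs, with $E=\partial\Omega$ Ahlfors $\alpha$-regular.
\end{cori}

The main theorem is stronger in two ways. It applies to gauges arbitrarily close to $r^{d}$, and it shows that a finite upper density must vanish at a summable rate.

\begin{definition}
A {\it gauge} is a continuous nondecreasing function $h$ on $[0,\infty)$ that vanishes only at $0$ and satisfies $h(2r)\leq C_{h}h(r)$. We write $\cH^{h}$ for the associated Hausdorff measure and set
\[
\theta^{h,*}(\mu,\xi)=\limsup_{r\to0}\frac{\mu(B(\xi,r))}{h(r)},
\]
with $\alpha$ in place of $h$ when $h(r)=r^{\alpha}$. We say that $h$ is {\it attained} if there are a domain $\Omega\subseteq\bR^{d+1}$ and a Borel set $E$ with $\omega_{\Omega}(E)>0$ and $\omega_{\Omega}|_{E}\ll\cH^{h}|_{E}\ll\omega_{\Omega}|_{E}$.
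\end{definition}

\begin{thmi}
Let $\Omega\subseteq\bR^{d+1}$ be any domain, $x_{0}\in\Omega$, and $\omega=\omega_{\Omega}^{x_{0}}$. Let $h(r)=r^{d}\phi(r)$ be a gauge such that $\phi$ is nondecreasing and $\phi(r)\to0$ as $r\to0$. Then, for $\omega$-almost every $\xi$ with $\theta^{h,*}(\omega,\xi)<\infty$,
\begin{equation}\label{e:main}
\theta^{h,*}(\omega,\xi)=0\qquad\text{and}\qquad\int_{0}^{1}\frac{\omega(B(\xi,r))}{h(r)}\,\frac{d\phi(r)}{\phi(r)}<\infty .
\end{equation}
In particular, $h$ is not attained.
\end{thmi}

For $h(r)=r^{\alpha}$, the integral in \eqref{e:main} converges exactly when the Riesz potential of $\omega$ at $\xi$ is finite. This gives the next corollary.

\begin{corii}
Let $\alpha>d$. For $\omega$-almost every $\xi$,
\[
\theta^{\alpha,*}(\omega,\xi)<\infty\quad\text{if and only if}\quad\int\frac{d\omega(y)}{|\xi-y|^{\alpha}}<\infty .
\]
Consequently, if $\omega|_{E}\ll\cH^{\alpha}$, then $\omega$ vanishes on every Borel subset of $E$ of zero capacity for the kernel $|x|^{-\alpha}$.
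\end{corii}

Indeed, the potential is then finite almost everywhere on $E$ (see Lemma \ref{l:dens}), and $\omega$ has finite energy on any set where its potential is bounded. Sets of $\sigma$-finite $\cH^{\alpha}$-measure have zero capacity, but they are not the only ones. So even for the domains considered in \cite{AM18,Tol21}, Corollary II says more than the failure of mutual absolute continuity.

We turn to $\alpha<d$, where examples of Bishop and Volberg are reported in \cite{AM18,DJJ23}. David, Jeznach and Julia \cite{DJJ23} found the first Ahlfors regular examples, for $\alpha$ close enough to $d-1$. Cai, Jeznach and Tolsa \cite{CJT26} then obtained all $\alpha\in(0,1)$ in the plane. We obtain the whole range in higher dimensions, and general gauges as well.

\begin{thmii}
Let $h$ be a gauge with
\[
\lim_{r\to0}\frac{h(r)}{r^{d}}=\infty\qquad\text{and}\qquad\liminf_{r\to0}\frac{h(r)}{r^{d-1}}=0 .
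\]
There is a Cantor set $K\subseteq\bR^{d+1}$ such that, for $\Omega=\bR^{d+1}\setminus K$ and every $x_{0}\in\Omega$, the measures $\omega_{\Omega}^{x_{0}}$ and $\cH^{h}|_{K}$ are comparable. If $h(r)=r^{\alpha}$ with $d-1<\alpha<d$, then $K$ can be taken Ahlfors $\alpha$-regular.
\end{thmii}

\begin{coriii}
Let $h$ be a gauge such that $h(r)/r^{d}$ is either monotone or bounded away from zero on $(0,1]$. Then $h$ is attained if and only if
\[
\liminf_{r\to0}\frac{h(r)}{r^{d-1}}=0\qquad\text{and}\qquad\liminf_{r\to0}\frac{h(r)}{r^{d}}>0 .
\]
\end{coriii}

Suppose that $h$ is attained. By Section \ref{s:dens} we may take $\cH^{h}(E)<\infty$. If the first condition failed, we would have $\cH^{d-1}(E)<\infty$, so $E$ would be polar and $\omega_\Omega(E)=0$ \cite[Theorems 5.9.4 and 6.5.5]{AG}. The second condition follows from Theorem I. Conversely, suppose that both conditions hold. If the second lower limit is infinite, Theorem II applies. If it is finite, then $\cH^{h}$ and $\cH^{d}$ are comparable on a sphere, and a ball is an example. This proves Corollary III, and Corollary I follows.

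In view of the planar case, one might expect that no gauge with $h(r)=o(r^{d})$ is attained. This is false, so the monotonicity in Theorem I cannot be dropped.

\begin{thmiii}
For every $d\geq2$ there are a gauge $h$ with $h(r)/r^{d}\to0$ as $r\to0$, a domain $\Omega\subseteq\bR^{d+1}$, and a Borel set $E\subseteq\partial\Omega$ such that $\omega_{\Omega}^{x_{0}}$ is comparable to $\cH^{h}|_{E}$ for every $x_0\in\Omega$. Moreover, $\cH^{h}(E)>0$.
\end{thmiii}

Theorem I rests on an inequality for subharmonic functions in which no domain appears.

\begin{lemi}
Let $B$ be a ball of radius $r$. Let $u\geq0$ be subharmonic in a neighborhood of $\overline{6B}$, and let $\mu=\Delta u$. Let $\delta:\bR^{d+1}\to(0,r]$ be $1$-Lipschitz, and put
\[
\Lambda(y)=\frac{1}{\delta(y)}\sup_{B(y,\delta(y))}u,\qquad y\in 5B .
\]
Then, with $C$ depending only on $d$,
\begin{equation}\label{e:lemI}
\Big(\frac{\mu(B)}{r^{d}}\Big)^{4}\leq C\Big(\frac{\sup_{6B}u}{r}\Big)^{2}\frac{1}{r^{d}}\int_{5B}\Lambda\,d\mu .
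\end{equation}
\end{lemi}

One should think of $\Lambda$ as the slope of $u$ at a stopping scale $\delta$. The lemma says that this slope cannot be small on average with respect to $\mu$, however the stopping scale is chosen. It also yields a short proof of the theorem of Lloret and Tolsa (Remark \ref{r:LT}).

Several ingredients have precedents. To prove Lemma I we test the subharmonicity of $|\nabla u|$ against a concave function of $u$. Tolsa \cite{Tol21} does this with $|\nabla u|^{2}$ and a power of $u$, through an identity that he traces back to Lewis and Vogel. Badger and Jain \cite[Lemmas 2.2 and 2.3]{BJ26} bound the Green function by mean values, without a capacity condition, and spread the Riesz measure over balls of variable radius. We use both devices. The examples in Theorem II share with those of \cite{DJJ23,CJT26} the plan of placing many children on a sphere and controlling the potential at each generation. Instead of correcting their positions mode by mode, we distribute the children according to the current equilibrium measure, much as in the homogenization of perforated domains \cite{CM82}.

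Two questions remain open. We do not classify the gauges for which $h(r)/r^{d}$ is not monotone and has lower limit zero; Theorem III shows that at least one of them is attained. We also do not know the smallest power of $\omega(B(\xi,r))/h(r)$ that could be used in the integral in \eqref{e:main}.

\section{Preliminaries}

\subsection{Notation}
We write $a\lesssim b$ if $a\leq Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. Constants may always depend on $d$, and further dependence is indicated where it occurs. Two measures are {\it comparable} if each is at most a constant multiple of the other. The ball $B(x,r)$ is open, $\cB(x,r)$ is its closure, and $\lambda B$ is the ball concentric with $B$ with $\lambda$ times its radius. We let $\cE(x)=c_{d}|x|^{1-d}$, with $-\Delta\cE$ equal to the unit mass at the origin. For an unbounded domain, harmonic measure is taken on the finite boundary.

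\subsection{Densities}\label{s:dens}
We use the standard density theorem; see \cite{RT61}, or \cite[Theorem 6.9]{Mat95}, whose proof applies to any gauge.

\begin{lemma}\label{l:dens}
Let $\mu$ be a finite Borel measure, $E$ a Borel set, and $\lambda\in(0,\infty)$. If $\theta^{h,*}(\mu,\cdot)\leq\lambda$ on $E$, then $\mu(E)\lesssim_{h}\lambda\cH^{h}(E)$. If $\theta^{h,*}(\mu,\cdot)\geq\lambda$ on $E$, then $\lambda\cH^{h}(E)\lesssim_{h}\mu(E)$.
\end{lemma}

Every Borel set of positive $\cH^{h}$-measure contains a compact set of positive and finite $\cH^{h}$-measure \cite{How95}. So if $h$ is attained, we may assume that $0<\cH^{h}(E)<\infty$. Lemma \ref{l:dens} then shows that $0<\theta^{h,*}(\omega_{\Omega},\cdot)<\infty$ almost everywhere on $E$. Thus the last assertion of Theorem I follows from \eqref{e:main}.

\subsection{Subharmonic functions and harmonic measure}
The facts in this subsection are classical; see \cite{AG,Lan72}. If $u$ is subharmonic near $\cB(x,r)$ and $\mu=\Delta u$, Jensen's formula reads
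\begin{equation}\label{e:jensen}
\fint_{\partial B(x,r)}u=u(x)+c\int_{0}^{r}\frac{\mu(B(x,t))}{t^{d}}\,dt,\qquad c=c(d)>0 .
\end{equation}
Suppose that $u\geq0$ and that $u$ is subharmonic near the larger ball in each estimate below. Then \eqref{e:jensen} gives
\begin{equation}\label{e:mass}
\mu(B(x,r))\lesssim r^{d-1}\sup_{B(x,3r/2)}u .
\end{equation}
Combined with the Poisson integral on $B(x,2r)$, it also gives
\begin{equation}\label{e:sup}
\sup_{B(x,r)}u\lesssim\int_{0}^{2r}\frac{\mu(B(x,t))}{t^{d}}\,dt\qquad\text{if }u(x)=0 .
\end{equation}

For any domain $\Omega$, the measure $\omega=\omega_{\Omega}^{x_{0}}$ is the balayage of the unit mass at $x_{0}$ onto $\Omega^{c}$. Hence
\begin{equation}\label{e:green}
u=\cE(\cdot-x_{0})-\cE*\omega
\end{equation}
is nonnegative and subharmonic in $\bR^{d+1}\setminus\{x_{0}\}$, with $\Delta u=\omega$ there. It vanishes on $\Omega^{c}$ outside a polar set. Since $\omega$ does not charge polar sets, $u=0$ $\omega$-almost everywhere.

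For a compact set $K$, let $\sigma_{K}$ be its equilibrium measure and let $g_{K}=1-\cE*\sigma_{K}$. Thus $\Delta g_{K}=\sigma_{K}$, and the mass of $\sigma_K$ is the capacity of $K$. For all the sets to which we apply this notation, the complement is connected, and $g_{K}$ is the unique continuous function that vanishes on $K$, is harmonic elsewhere, and tends to $1$ at infinity. If $K\subseteq K'$, the balayage of $\sigma_{K'}$ onto $K$ is $\sigma_{K}$. Taking $K'$ to be a large ball and using Harnack's inequality, we see that $\omega_{K^{c}}^{x_{0}}$ is comparable to $\sigma_{K}$ for each $x_{0}\notin K$.

We call $K$ {\it smooth} if it is the closure of a bounded open set with $C^{\infty}$ boundary and $K^{c}$ is connected. In that case $\sigma_{K}=|\nabla g_{K}|\,\cH^{d}|_{\partial K}$, where the gradient is taken from outside and $\cH^d$ is normalized as surface measure. The density is smooth and positive.

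\section{Proof of Lemma I}

By scaling, we may assume that $r=1$. Put
\[
m=\mu(B),\qquad S=\sup_{6B}u,\qquad I=\int_{5B}\Lambda\,d\mu .
\]
We may assume that $m>0$. By \eqref{e:mass}, $m\lesssim S$. We first replace $u$ by a smooth function.

\begin{lemma}\label{l:smooth}
There is a smooth function $v\geq0$ on $6B$ such that $f:=\Delta v\geq0$, $v\lesssim S$ on $5B$, $\int_{2B}f\geq m$, and
\begin{equation}\label{e:error}
\int_{4B}\big(v|\nabla f|+|\nabla v|f+vf\big)\lesssim I .
\end{equation}
\end{lemma}

\begin{proof}
Fix a smooth radial probability density with compact support in $B(0,1)$. Let $\varphi_{z}$ be its translate and dilate to $B(z,\delta(z)/10)$, again of integral one. Define
\[
f=\int_{6B}\varphi_{z}\,d\mu(z),\qquad w=\int_{6B}\big(\cE(\cdot-z)-\cE*\varphi_{z}\big)\,d\mu(z).
\]
Since $\delta$ is bounded below on $6B$, the function $f$ is smooth. Clearly $\int_{2B}f\geq m$. By the mean value property, $\cE(\cdot-z)-\cE*\varphi_{z}$ is nonnegative, vanishes outside $B(z,\delta(z)/10)$, and has integral $\lesssim\delta(z)^{2}$. We have $\Delta(u+w)=f$ in $6B$, so $u+w$ agrees almost everywhere in $6B$ with a smooth function $v\geq0$.

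Fix $y\in5B$ and write $\delta=\delta(y)$. If $B(z,\delta(z)/10)$ meets $B(y,\delta/2)$, the Lipschitz condition gives $\delta/3<\delta(z)<5\delta/3$ and $|z-y|<2\delta/3$. By \eqref{e:mass}, $\mu(B(y,2\delta/3))\lesssim\delta^{d}\Lambda(y)$. Therefore
\[
\sup_{B(y,\delta/2)}f\lesssim\frac{\Lambda(y)}{\delta},\qquad\fint_{B(y,\delta/2)}v=\fint_{B(y,\delta/2)}(u+w)\lesssim\delta\Lambda(y).
\]
The interior estimates for Poisson's equation now give
\begin{equation}\label{e:vbound}
v\lesssim\delta\Lambda(y)\quad\text{and}\quad|\nabla v|\lesssim\Lambda(y)\qquad\text{on }B(y,\delta/4).
\end{equation}
In particular $v(y)\lesssim S$. Only points $y\in5B$ contribute to $f$ on $4B$. For each of them, \eqref{e:vbound} and $\delta\leq1$ give
\[
\int\big(v|\nabla\varphi_{y}|+|\nabla v|\varphi_{y}+v\varphi_{y}\big)\lesssim\Lambda(y).
\]
Integrating with respect to $\mu$ proves \eqref{e:error}.
\end{proof}

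Fix cutoffs $\eta\in C_{c}^{\infty}(3B)$ and $\tilde\eta\in C_{c}^{\infty}(4B)$ with values in $[0,1]$, equal to $1$ on $2B$ and on $3B$ respectively. Since $\Delta(v^{2})\geq2|\nabla v|^{2}$,
\begin{equation}\label{e:cacc}
\int\tilde\eta f=\int v\Delta\tilde\eta\lesssim S,\qquad\int_{3B}|\nabla v|^{2}\leq\frac12\int v^{2}\Delta\tilde\eta\lesssim S^{2}.
\end{equation}
For $0<\tau\leq S$, put
\[
\psi=\tau(1-e^{-v/\tau}),\qquad J_{p}=\frac1\tau\int\eta\,e^{-v/\tau}|\nabla v|^{p}.
\]
Then $0\leq\psi\leq\min\{v,\tau\}$ and
\begin{equation}\label{e:dpsi}
\Delta\psi=e^{-v/\tau}f-\tau^{-1}e^{-v/\tau}|\nabla v|^{2}.
\end{equation}

\begin{lemma}\label{l:J}
We have $J_{2}\geq m-CI/\tau-C\tau$ and $J_{3}\lesssim I+\tau S$.
\end{lemma}

\begin{proof}
Test \eqref{e:dpsi} against $\eta$, and use $e^{-v/\tau}\geq1-v/\tau$ and \eqref{e:error}. This gives
\[
J_{2}=\int\eta e^{-v/\tau}f-\int\psi\Delta\eta\geq m-CI/\tau-C\tau .
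\]
Testing against $\tilde\eta$ instead, and using \eqref{e:cacc}, we get
\begin{equation}\label{e:layer}
\int_{3B}e^{-v/\tau}|\nabla v|^{2}\lesssim\tau(S+\tau)\lesssim\tau S .
\end{equation}

For $s>0$, the function $q=(|\nabla v|^{2}+s)^{1/2}$ is a convex function of $\nabla v$, so $\Delta q\geq q^{-1}\nabla v\cdot\nabla f\geq-|\nabla f|$. We test this against $\eta\psi\geq0$ and let $s\to0$. By \eqref{e:dpsi},
\begin{align*}
-\int\eta\psi|\nabla f|&\leq\int|\nabla v|\,\Delta(\eta\psi)\\
&=\int|\nabla v|\big(\psi\Delta\eta+2e^{-v/\tau}\nabla\eta\cdot\nabla v+\eta e^{-v/\tau}f\big)-J_{3}.
\end{align*}
Hence
\[
J_{3}\lesssim\int_{3B}\big(v|\nabla f|+|\nabla v|f\big)+\tau\int_{3B}|\nabla v|+\int_{3B}e^{-v/\tau}|\nabla v|^{2}.
\]
By \eqref{e:error}, \eqref{e:cacc} and \eqref{e:layer}, the right side is $\lesssim I+\tau S$.
\end{proof}

Now take $\tau=cm^{3}/S^{2}$, where $c=c(d)>0$ is small. Since $m\lesssim S$, we have $\tau\lesssim cm$, and $\tau\leq S$ if $c$ is small. Suppose that $I\leq c\tau m$. Lemma \ref{l:J} then gives $J_{2}\geq m/2$ and $J_{3}\lesssim\tau S$. Also $J_{0}\lesssim1/\tau$. By H\"older's inequality,
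\[
m^{3}\lesssim J_{2}^{3}\leq J_{3}^{2}J_{0}\lesssim\tau S^{2}=cm^{3},
\]
which is impossible for small $c$. Therefore $I>c\tau m=c^{2}m^{4}/S^{2}$, and this is \eqref{e:lemI}. \qed

\section{Proof of Theorem I}

In this section, constants may depend on $C_{h}$. We set $\phi(0)=0$ and note that $\phi(2r)\lesssim\phi(r)$. Let $u$ be as in \eqref{e:green}, and write
\[
\Theta(\xi,r)=\frac{\omega(B(\xi,r))}{r^{d}},\qquad\overline\Theta(\xi,r)=\frac1r\int_{0}^{r}\Theta(\xi,t)\,dt .
\]
Up to a null set, $\{\theta^{h,*}(\omega,\cdot)<\infty\}$ is a countable union of compact sets $E\subseteq\partial\Omega$ with the following properties: $u=0$ on $E$, and for some $M$ we have $\omega(B(\xi,r))\leq Mh(r)$ for all $\xi\in E$ and $r>0$. It is enough to prove \eqref{e:main} almost everywhere on one such set. After replacing $h$ by $Mh$, we have $\Theta(\xi,r)\leq\phi(r)$ on $E$. Let $R=\dist(x_{0},\partial\Omega)/20$. By \eqref{e:sup},
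\begin{equation}\label{e:usup}
\sup_{B(\xi,r)}u\lesssim r\,\overline\Theta(\xi,2r)\lesssim r\phi(r)\qquad\text{for }\xi\in E,\ r\leq6R .
\end{equation}

Fix $\xi\in E$ and $r\leq R$. We apply Lemma I to $B(\xi,r)$ with
\[
\delta(y)=\min\{r,\dist(y,E)+s\},\qquad s>0 .
\]
If $y\in B(\xi,5r)$, then $\dist(y,E)\leq5\delta(y)$. So $B(y,\delta(y))$ lies in a ball of radius $6\delta(y)$ centered on $E$, and \eqref{e:usup} gives $\Lambda(y)\lesssim\phi(\dist(y,E)+s)$. Put $\Phi(y)=\phi(\dist(y,E))$, which vanishes on $E$. Letting $s\to0$, we obtain
\begin{equation}\label{e:key}
\Theta(\xi,r)^{4}\lesssim\overline\Theta(\xi,12r)^{2}\,\frac{1}{r^{d}}\int_{B(\xi,5r)}\Phi\,d\omega .
\end{equation}

The right side of \eqref{e:key} is $\lesssim\phi(r)^{3}r^{-d}\omega(B(\xi,5r)\setminus E)$. If $\xi$ is a point of density of $E$ for $\omega$, then $\omega(B(\xi,5r)\setminus E)=o(h(r))$. Hence $\Theta(\xi,r)=o(\phi(r))$ at such points, which proves the first part of \eqref{e:main}.

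For the second part, let $\ve\in(0,1)$. Either $\Theta(\xi,r)\leq\ve\overline\Theta(\xi,12r)$, or else \eqref{e:key} gives
\[
\Theta(\xi,r)\lesssim\frac{\ve^{-2}}{\omega(B(\xi,r))}\int_{B(\xi,5r)}\Phi\,d\omega .
\]
Covering $B(y,5r)$ by boundedly many balls of radius $r/2$, we see that
\[
\int_{B(y,5r)}\frac{d\omega(\xi)}{\omega(B(\xi,r))}\lesssim1\qquad\text{for every }y.
\]
Define $A(r)=\sup_{t\leq r}\int_{E}\Theta(\xi,t)\,d\omega(\xi)$, so that $A(r)\leq\phi(r)$. Integrating the two alternatives over $E$ and using Fubini's theorem, we get
\begin{equation}\label{e:rec}
A(r)\leq\ve A(12r)+C\ve^{-2}\int_{\{\dist(\cdot,E)<5r\}}\Phi\,d\omega\qquad\text{for }r\leq R .
\end{equation}

Choose an integer $n\geq1$ with $\phi(12r)\leq2^{n}\phi(r)$ for all $r$, and $k_{0}$ with $2^{-k_{0}}<\phi(R)$. For $k\geq k_{0}$, let $r_{k}<R$ be the largest radius with $\phi(r_{k})=2^{-k}$, and put $a_{k}=2^{k}A(r_{k})\leq1$. If $k\geq k_{0}+n$, then $12r_{k}\leq r_{k-n}$. So \eqref{e:rec} with $\ve=2^{-n-1}$ yields
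\[
a_{k}\leq\frac12a_{k-n}+C\int_{\{\Phi\leq2^{n-k}\}}2^{k}\Phi\,d\omega .
\]
At each point, the sum of $2^{k}\Phi$ over those $k$ with $\Phi\leq2^{n-k}$ is at most $2^{n+1}$. Summing over $k_0+n\leq k\leq N$, absorbing the first term on the right, and letting $N\to\infty$, we find that $\sum a_{k}<\infty$. Finally,
\[
\int_{E}\int_{0}^{r_{k_{0}}}\frac{\Theta(\xi,r)}{\phi(r)^{2}}\,d\phi(r)\,d\omega(\xi)\leq\sum_{k\geq k_{0}}A(r_{k})(2^{k+1}-2^{k})=\sum_{k\geq k_{0}}a_{k}<\infty .
\]
This proves the second part of \eqref{e:main}. \qed

\begin{remark}\label{r:LT}
The theorem of \cite{LT26} can be recovered in the same way. If it failed, there would be a compact set $E$ with $\omega(E)>0$ on which $u=0$, $\Theta(\xi,r)\to0$ uniformly, and $\Theta(\xi,t)\leq M\Theta(\xi,r)$ for $t\leq r\leq r_{0}$. With $\delta$ as above and $r$ small, we have $\Lambda\lesssim M\Theta(\xi,22r)$ on $B(\xi,5r)$, and $\Lambda\to0$ on $E$ as $s\to0$. Lemma I gives
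\[
\omega(B(\xi,r))^{4}\lesssim M^{3}\omega(B(\xi,22r))^{3}\,\omega(B(\xi,5r)\setminus E).
\]
This is impossible, since almost every $\xi\in E$ is a point of density and has arbitrarily small radii $r$ with $\omega(B(\xi,22r))\leq22^{d+2}\omega(B(\xi,r))$.
\end{remark}

\section{Proof of Theorem II}

The next lemma replaces a smooth set by many small copies of a given shape $F$, spaced about $\ell$ apart and of size $\rho$. In this section $F$ will be a ball. General shapes are needed for Theorem III.

\begin{lemma}\label{l:cloud}
Given $C_{0}\geq1$ and $c_{0}\in(0,1]$, there is $\ve>0$ such that the following holds, with constants depending only on $d$, $C_{0}$ and $c_{0}$. Let $K$ and $F$ be smooth compact sets with $\cB(0,c_{0})\subseteq F\subseteq\cB(0,1)$, and let $\tau\in(0,1]$. Let $\rho$ and $\ell$ be positive functions on $\partial K$, with $\ell$ being $\frac1{10}$-Lipschitz. Suppose that, for every $z\in\partial K$,
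\begin{equation}\label{e:a}
C_{0}^{-1}\leq\frac{\sigma_{K}(B(z,t))}{\tau\rho(z)^{d-1}(t/\ell(z))^{d}}\leq C_{0}\qquad\text{for }0<t\leq30\ell(z),
\end{equation}
and
\begin{equation}\label{e:b}
P(y):=\int\frac{\ell(\zeta)^{2}\,d\sigma_{K}(\zeta)}{(|y-\zeta|+\ell(\zeta))^{d+1}}\leq\ve\tau\qquad\text{for }y\in B(z,4\ell(z)).
\end{equation}
Then there are finitely many points $z_{i}\in\partial K$ and $b_{i}\in\bR^{d+1}$ such that, with $\ell_{i}=\ell(z_{i})$, $\rho_{i}=\rho(z_{i})$ and $K'=\bigcup_{i}(b_{i}+\rho_{i}F)$:
\begin{enumerate}[(1)]
\item The balls $B(z_{i},\ell_{i})$ are pairwise disjoint. So are the balls $B(b_{i},4\rho_{i})$, and $B(b_{i},4\rho_{i})\subseteq B(z_{i},4\ell_{i})$.
\item $g_{K'}(y)\sim\tau g_{F}((y-b_{i})/\rho_{i})$ for $y\in\cB(b_{i},2\rho_{i})$.
\item $g_{K}\lesssim\tau$ on each ball $B(z,11\ell(z))$, $z\in\partial K$, and $|g_{K'}-g_{K}|\lesssim\tau$ on $\bR^{d+1}$.
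\end{enumerate}
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_{K}$ and $N=\bigcup_{z\in\partial K}B(z,4\ell(z))$. By \eqref{e:sup}, \eqref{e:a} and \eqref{e:b},
\begin{equation}\label{e:gsmall}
\sup_{B(z,11\ell(z))}g_{K}\lesssim\tau\Big(\frac{\rho(z)}{\ell(z)}\Big)^{d-1}\lesssim P(z)\leq\ve\tau\qquad\text{for }z\in\partial K .
\end{equation}
In particular, $\rho/\ell$ is small when $\ve$ is.

{\it Choice of the points.} Take a maximal family of points $z_{i}\in\partial K$ such that the balls $B(z_{i},\ell_{i})$ are disjoint. Let $W_{i}$ be the set of points of $\bR^{d+1}$ that are at least as close to $z_{i}$ as to every other $z_{j}$. The sets $W_{i}$ are convex, have disjoint interiors, and satisfy $W_{i}\supseteq B(z_{i},\ell_{i}/2)$. By maximality and the Lipschitz condition, each $z\in\partial K$ is within $\frac{20}{9}\ell(z)$ of some $z_{j}$. It follows that $\partial K\cap W_{i}\subseteq B(z_{i},3\ell_{i})$, and that $\ell\sim\ell_{i}$ on this set.

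Partition $\partial K$ into Borel sets $Q_{i}\subseteq W_{i}$. Then $Q_i\supseteq\partial K\cap B(z_i,\ell_i/2)$, and \eqref{e:a} gives
\[
m_{i}:=\sigma(Q_{i})\sim\sigma(B(z_{i},\ell_{i}/4))\sim\tau\rho_{i}^{d-1}.
\]
Let $b_{i}\in B(z_{i},3\ell_{i})$ be the barycenter of $\sigma|_{Q_{i}}$. It is a convex combination of a point of $B(z_{i},\ell_{i}/4)$, with weight $\gtrsim1$, and a point of $W_{i}$. By convexity, $W_{i}$ contains a ball $D_{i}=B(b_{i},c_{1}\ell_{i})$ with $1\lesssim c_{1}<1$. The balls $D_{i}\subseteq B(z_i,4\ell_i)$ are disjoint, and (1) follows if $\ve$ is small.

{\it The discrete potential.} Let $V=\sum_{j}m_{j}\cE(\cdot-b_{j})$. We claim that
\begin{equation}\label{e:cell}
\big|m_{j}\cE(y-b_{j})-\cE*(\sigma|_{Q_{j}})(y)\big|\lesssim\frac{m_{j}\ell_{j}^{2}}{(|y-z_{j}|+\ell_{j})^{d+1}}\qquad\text{for }y\notin D_{j}.
\end{equation}
If $|y-z_{j}|\geq10\ell_{j}$, this follows from Taylor's formula, since the linear term integrates to zero. If $|y-z_{j}|<10\ell_{j}$, then \eqref{e:jensen} and \eqref{e:gsmall} give
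\begin{equation}\label{e:near}
\cE*(\sigma|_{Q_{j}})(y)\lesssim\int_{0}^{\ell_{j}}\frac{\sigma(B(y,t))}{t^{d}}\,dt+m_{j}\ell_{j}^{1-d}\lesssim m_{j}\ell_{j}^{1-d}.
\end{equation}
The point mass obeys the same bound outside $D_{j}$, so \eqref{e:cell} holds.

The right sides of \eqref{e:cell} add up to $\lesssim P(y)$. When $y\in D_{i}$, we use \eqref{e:near} in place of \eqref{e:cell} for the index $i$. Since $\cE*\sigma=1-g_{K}$, we conclude from \eqref{e:b} and \eqref{e:gsmall} that
\begin{equation}\label{e:V}
V(y)=1+O(\ve\tau)+\sum_{i}\mathbf 1_{D_{i}}(y)\,m_{i}\cE(y-b_{i})\qquad\text{for }y\in N .
\end{equation}

{\it Comparison with $g_{K'}$.} We have $m_{i}\cE(y-b_{i})\sim\tau(\rho_{i}/|y-b_{i}|)^{d-1}$. So for small $\ve$ there are constants $c,C>0$, independent of $\ve$, such that $1+c\tau\leq V\leq1+C\tau$ on $\partial K'$. By the maximum principle,
\begin{equation}\label{e:sandwich}
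\frac{V}{1+C\tau}\leq1-g_{K'}\leq\frac{V}{1+c\tau}\qquad\text{outside }K'.
\end{equation}
The first inequality and \eqref{e:V} show that $g_{K'}\lesssim\tau$ on $N$. Now fix a large constant $M\geq2$, and then take $\ve$ small. We get $B(b_{i},2M\rho_{i})\subseteq D_{i}$ and $V\leq1+c\tau/2$ on $\partial B(b_{i},M\rho_{i})$. The second inequality in \eqref{e:sandwich} gives $g_{K'}\gtrsim\tau$ on this sphere. By Harnack's inequality, $g_{K'}\sim\tau$ on $\partial B(b_{i},2\rho_{i})$. Since $g_{F}\sim1$ on $\partial B(0,2)$, the maximum principle yields (2).

Finally, $g_{K'}\lesssim\tau$ on $\partial K$, and hence on $K$ by subharmonicity. By \eqref{e:gsmall}, $g_{K}\lesssim\tau$ on $K'$. The difference $g_{K'}-g_{K}$ is harmonic off $K\cup K'$ and vanishes at infinity, so (3) follows.
\end{proof}

We now iterate. Let $K_{0}=\cB(0,r_{0})$ and $\tau_{0}=1$. Suppose that each $K_{k}$ is obtained from $K_{k-1}$ by Lemma \ref{l:cloud}, with $\tau=\tau_{k}$, $F=F_{k}$, and fixed $C_{0},c_{0}$. Write $g_{k}=g_{K_{k}}$ and $\sigma_{k}=\sigma_{K_{k}}$. The balls $\cB(b_{i},2\rho_{i})$ produced at step $k$ are the {\it pieces} of generation $k$, and $z_{i}$ is the {\it base point} of $\cB(b_{i},2\rho_{i})$. The only piece of generation $0$ is $\cB(0,2r_{0})$. Assume that at every step
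\begin{equation}\label{e:nest}
\tau_{k}\leq\lambda\tau_{k-1}\quad\text{and}\quad16\,\ell(z)\leq\text{the radius of the piece containing }z,
\end{equation}
where $z\in\partial K_{k-1}$ and the piece is of generation $k-1$. By (1), each piece then lies in the piece of the previous generation that contains its base point, and the radii tend to zero. Let $K$ be the set of points that lie in a piece of every generation.

\begin{lemma}\label{l:limit}
If $\lambda$ is small enough, depending on $d$, $C_{0}$ and $c_{0}$, then $K$ is a Cantor set with connected complement and $|g_{K}-g_{k}|\lesssim\tau_{k+1}$. For each piece of generation $k\geq1$,
\begin{equation}\label{e:piece}
\sigma_{K}(B(b_{i},4\rho_{i}))=\sigma_{K}(\cB(b_{i},2\rho_{i}))\sim\tau_{k}\rho_{i}^{d-1}\sim\sigma_{k-1}(B(z_{i},\ell_{i})).
\end{equation}
\end{lemma}

\begin{proof}
The complement of $K$ is an increasing union of connected sets. By (3), the functions $g_{k}$ converge uniformly to a continuous function $g$, with $|g-g_{k}|\lesssim\tau_{k+1}$. The limit is harmonic off $K$ and tends to $1$ at infinity. It vanishes on $K$, because $g_{k}\lesssim\tau_{k}$ on the pieces of generation $k$. Hence $g=g_{K}$.

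Comparing normal derivatives in (2), and using that $F_{k}$ has capacity $\sim1$, we get $\sigma_{k}(\cB(b_{i},2\rho_{i}))\sim\tau_{k}\rho_{i}^{d-1}$. Test $\Delta(g-g_{k})$ against a cutoff that equals $1$ on $\cB(b_{i},2\rho_{i})$ and is supported in $B(b_{i},4\rho_{i})$. This shows that the masses given to the piece by $\sigma_{K}$ and $\sigma_{k}$ differ by $O(\lambda\tau_{k}\rho_{i}^{d-1})$. Together with \eqref{e:a}, this proves \eqref{e:piece}. Every piece has positive mass and $\sigma_{K}$ has no atoms, so the totally disconnected set $K$ is perfect.
\end{proof}

\begin{proof}[Proof of Theorem II]
Let $\phi(r)=h(r)/r^{d}$, and let $\lambda>0$ be small, depending only on $d$. We choose radii $r_{k}\downarrow0$ such that $\Theta_{k}=\phi(r_{k})$ and $\tau_{k}=r_{k}\Theta_{k}$ satisfy
\begin{equation}\label{e:scales}
\tau_{k+1}\leq\lambda\tau_{k},\qquad\Theta_{k}\leq\lambda\Theta_{k+1},\qquad\phi\geq\Theta_{k}\ \text{ on }(0,r_{k}].
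\end{equation}
To do so, take a small $r$ for which $r\phi(r)$ is small, and let the next radius be a point where $\phi$ attains its minimum on $(0,r]$. If $h(r)=r^{\alpha}$, we simply take $r_{k}=q^{k}$ with $q$ small. Multiplying $h$ by a constant, we may assume that $\tau_{0}=1$.

We iterate Lemma \ref{l:cloud} with $F=\cB(0,1)$, using $\rho\equiv r_{k}$ at step $k$. Suppose that $K_{k}$ is a union of balls $\cB(b,r_{k})$, that the balls $B(b,4r_{k})$ are disjoint, and that
\begin{equation}\label{e:ind}
C_{1}^{-1}\tau_{k}\leq g_{k}\leq C_{1}\tau_{k}\qquad\text{on each }\partial B(b,2r_{k}).
\end{equation}
This holds for $k=0$ if $C_{1}$ is large. Put $\kappa_{b}=r_{k}^{-1}\max_{\partial B(b,2r_{k})}g_{k}$. By Harnack's inequality and comparison with a radial harmonic function, $|\nabla g_{k}|\sim\kappa_{b}$ on $\partial B(b,r_{k})$. The constants here do not depend on $C_{1}$. Define
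\[
\ell=\big(h(r_{k+1})/\kappa_{b}\big)^{1/d}\quad\text{on }\partial B(b,r_{k}),\qquad\bar\ell=\big(h(r_{k+1})/\Theta_{k}\big)^{1/d}.
\]
Then $\ell\sim_{C_{1}}\bar\ell$ and $(\bar\ell/r_{k})^{d}=h(r_{k+1})/h(r_{k})\leq\lambda$. So for small $\lambda$, the function $\ell$ is $\frac1{10}$-Lipschitz and \eqref{e:nest} holds. Since $\tau_{k+1}r_{k+1}^{d-1}=h(r_{k+1})=\kappa_{b}\ell^{d}$, condition \eqref{e:a} holds with a constant $C_{0}$ that depends only on $d$.

The function $|\nabla g_{k}|$ is subharmonic outside $K_{k}$ and vanishes at infinity. Hence $|\nabla g_{k}|\lesssim_{C_{1}}\Theta_{k}$ everywhere. Testing $\Delta g_{k}$ against a cutoff gives
\begin{equation}\label{e:growth}
\sigma_{k}(B(y,t))\lesssim_{C_{1}}\Theta_{k}t^{d}\qquad\text{for all }y\in\bR^{d+1},\ t>0 .
\end{equation}
Summing over dyadic annuli, we obtain
\[
P(y)\lesssim_{C_{1}}\Theta_{k}\bar\ell=\tau_{k+1}(\Theta_{k}/\Theta_{k+1})^{1-1/d}\leq\lambda^{1/2}\tau_{k+1}.
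\]
Thus \eqref{e:b} holds for small $\lambda$, and Lemma \ref{l:cloud} produces $K_{k+1}$. By (2), it satisfies \eqref{e:ind} with a constant that depends only on $d$ and $C_{0}$. We may therefore fix first $C_{1}$ and then $\lambda$, both depending only on $d$, and the induction closes.

Let $K$ be the limit set. By \eqref{e:piece}, each piece of generation $k\geq1$ has $\sigma_{K}$-measure $\sim h(r_{k})$. Let $r_{k+1}\leq r\leq r_{k}$. If a piece of generation $k+1$ meets $B(y,r)$, then the corresponding ball $B(z_{i},\ell_{i})$ lies in $B(y,r+C\bar\ell)$. These balls are disjoint. So \eqref{e:piece}, \eqref{e:growth} and \eqref{e:scales} give
\[
\sigma_{K}(B(y,r))\lesssim\Theta_{k}(r+\bar\ell)^{d}\lesssim\Theta_{k}r^{d}+h(r_{k+1})\leq2h(r).
\]
Hence $\sigma_{K}\lesssim\cH^{h}|_{K}$. Conversely, cover a compact set $Z\subseteq K$ by the pieces of generation $k$ that meet it, and let $k\to\infty$. This gives $\cH^{h}(Z)\lesssim_{h}\sigma_{K}(Z)$. So $\cH^{h}|_{K}$ is comparable to $\sigma_{K}$, and thus to harmonic measure.

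If $h(r)=r^{\alpha}$ and $r_{k}=q^{k}$, then for $\xi\in K$ and $r\leq1$ the ball $B(\xi,r)$ contains a piece of radius $\sim_{q}r$. Therefore $\sigma_{K}(B(\xi,r))\sim_{q}r^{\alpha}$, and $K$ is Ahlfors $\alpha$-regular.
\end{proof}

\section{Proof of Theorem III}

We alternate two operations. Inserting an approximation of a Wolff snowflake lowers the density on most of the boundary, and Lemma \ref{l:cloud} then raises it to a common value. The following result is due to Wolff for $d=2$, and to Lewis, Verchota and Vogel in general.

\begin{theorem}[\cite{Wol95,LVV05}]\label{t:wolff}
For $d\geq2$ there is a bounded non-tangentially accessible domain in $\bR^{d+1}$ whose harmonic measure $\omega$ satisfies
\[
\liminf_{r\to0}\frac{\log\omega(B(\xi,r))}{\log r}>d\qquad\text{for }\omega\text{-almost every }\xi .
\]
\end{theorem}

Invert this domain about the pole and rescale. The Kelvin transform of its Green function gives a multiple of $g_{W}$, where $W$ is a compact set with connected complement and the following properties:
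\begin{enumerate}[(i)]
\item $\cB(0,c_{0})\subseteq W\subseteq B(0,1)$ for some $c_{0}>0$;
\item for $\xi\in\partial W$ and $r\leq1$, the set $W\cap B(\xi,r)$ contains a ball of radius $\gtrsim r$;
\item $\sigma_{W}(B(\xi,r))=o(r^{d})$ as $r\to0$, for $\sigma_{W}$-almost every $\xi$.
\end{enumerate}
In this section, constants may depend on $W$.

\begin{lemma}\label{l:shape}
For every $p>0$ there is $L\geq1$ with the following property. For every $\eta>0$ there are a smooth compact set $F$ with $\cB(0,c_{0})\subseteq F\subseteq\cB(0,1)$ and a relatively open set $G\subseteq\partial F$ such that $\sigma_{F}(\partial F\setminus G)\leq p$ and
\[
|\nabla g_{F}(z)|\leq\eta,\qquad g_{F}(y)\leq L|y-z|\qquad\text{for }z\in G,\ y\in\bR^{d+1}.
\]
\end{lemma}

\begin{proof}
We may assume that $\eta\leq1$, and it is enough to prove the three estimates up to constant factors. By (iii) we can choose first $L=L(p)$, and then $s_{0}=s_{0}(p,\eta)$, so that the set
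\[
Z=\Big\{\xi\in\partial W:\ \sup_{r>0}\frac{\sigma_{W}(B(\xi,r))}{r^{d}}\leq L,\ \ \sup_{r\leq s_{0}}\frac{\sigma_{W}(B(\xi,r))}{r^{d}}\leq\eta\Big\}
\]
satisfies $\sigma_{W}(\partial W\setminus Z)\leq p$. Let $F=\{g_{W}\leq t\}$, where $t\in(0,1/2)$ is a regular value of $g_W$. By the maximum principle $F^c$ is connected, so $F$ is smooth, and $g_{F}=(g_{W}-t)_{+}/(1-t)$. We take $t$ so small that $F\subseteq B(0,1)$ and $s(z):=\dist(z,W)\leq s_{0}/6$ on $\partial F$. Put
\[
G=\{z\in\partial F:\ B(z,2s(z))\cap Z\neq\emptyset\}.
\]

Let $z\in G$, $s=s(z)$, and $\xi\in B(z,2s)\cap Z$. By \eqref{e:sup}, $g_{W}\lesssim\eta s$ on $B(z,s)$, so $|\nabla g_{W}|\lesssim\eta$ on $B(z,s/2)$. This gives the gradient bound, and also the bound on $g_{F}(y)$ for $|y-z|<s/2$. For the remaining $y$, \eqref{e:sup} gives $g_{W}(y)\lesssim L|y-\xi|\lesssim L|y-z|$.

If $z\in\partial F\setminus G$, then (ii) and the maximum principle show that
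\[
\omega_{W^{c}}^{z}(\partial W\setminus Z)\geq\omega_{W^{c}}^{z}(B(z,2s(z)))\gtrsim1 .
\]
Since $\sigma_{W}=\int\omega_{W^{c}}^{z}\,d\sigma_{F}(z)$, we get $\sigma_{F}(\partial F\setminus G)\lesssim\sigma_{W}(\partial W\setminus Z)\leq p$.
\end{proof}

Let $L_{k}$ be the constant of Lemma \ref{l:shape} for $p=2^{-k}$. We may assume that $L_k$ increases with $k$. Put $\Theta_{k}=1/(kL_{k})$, and let $A$ be a large constant. Starting from $K_{0}=\cB(0,1)$ and $\Gamma_{0}=\emptyset$, we construct smooth sets $K_{k}$ and relatively open sets $\Gamma_{k}\subseteq\partial K_{k}$.

Given $K_{k-1}$, let $\kappa=|\nabla g_{k-1}|$ on $\partial K_{k-1}$, and define
\[
T=\max\{\Theta_{k},A\kappa\},\qquad\rho=\tau_{k}/T,\qquad\ell=\rho\,(T/\kappa)^{1/d},
\]
where $\tau_{k}$ will be chosen last. Thus $\ell$ is $\tau_{k}$ times a fixed positive Lipschitz function, and $\tau_{k}\rho^{d-1}\ell^{-d}=\kappa$. For all small $\tau_{k}$, therefore, $\ell$ is $\frac1{10}$-Lipschitz, \eqref{e:nest} holds, and \eqref{e:a} holds with $C_{0}=C_0(d)$.

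To check \eqref{e:b}, fix $s>0$, independent of $\tau_k$, such that $\partial K_{k-1}$ is nearly flat and $\kappa$ and $T$ vary by at most a factor of $2$ in each ball $B(z,s)$, $z\in\partial K_{k-1}$. Let $y\in B(z,4\ell(z))$. The contribution of $B(z,s)$ to $P(y)$ is
\[
\lesssim\kappa(z)\ell(z)=\tau_{k}\big(\kappa(z)/T(z)\big)^{1-1/d}\leq A^{-1/2}\tau_{k},
\]
and the remainder is $O(\tau_{k}^{2})$ as $\tau_{k}\to0$. So \eqref{e:b} holds if $A$ is large, independently of $k$, and $\tau_{k}$ is small.

Take $F_{k}$ and $G_{k}$ from Lemma \ref{l:shape}, with $p=2^{-k}$ and with $\eta$ so small that $\eta\max T$ is much less than $\Theta_{k+1}/A$. Let $K_{k}=\bigcup(b_{i}+\rho_{i}F_{k})$ be given by Lemma \ref{l:cloud}, and let $\Gamma_{k}=\bigcup(b_{i}+\rho_{i}G_{k})$. Comparing normal derivatives in (2), and noting that $K_{k}\subseteq\cB(0,2)$ has bounded capacity, we obtain
\begin{equation}\label{e:Gamma}
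|\nabla g_{k}|\leq\Theta_{k+1}/A\ \text{ on }\Gamma_{k},\qquad\sigma_{k}(\partial K_{k}\setminus\Gamma_{k})\lesssim2^{-k}.
\end{equation}
Since $K_{k}$ is smooth, there is $M_{k}$ such that
\begin{equation}\label{e:taylor}
g_{k}(y)\leq|\nabla g_{k}(z)|\,|y-z|+M_{k}|y-z|^{2}\qquad\text{for }z\in\partial K_{k},\ y\in\bR^{d+1}.
\end{equation}
Put $r_{k}=\tau_{k}/\Theta_{k}$ and $m_{k}=\Theta_{k}r_{k}^{d}$. For $k\geq2$, we take $\tau_{k}$ so small that also
\begin{equation}\label{e:small}
M_{k-1}r_{k}\leq\Theta_{k},\qquad r_{k}\leq\Theta_{k}r_{k-1},\qquad\sum_{z_{i}\notin\Gamma_{k-1}}\sigma_{k-1}(B(z_{i},\ell_{i}))\lesssim2^{-k}.
\end{equation}
The last condition can be met by \eqref{e:Gamma}: the balls in the sum are disjoint, and they lie in an arbitrarily small neighborhood of the closed set $\partial K_{k-1}\setminus\Gamma_{k-1}$. This completes the construction. Let $K$ be the limit set and $\sigma=\sigma_{K}$.

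Define
\[
h(r)=\min\Big\{m_{k},\ \frac{r^{d}}{k},\ m_{k+1}\Big(\frac{r}{r_{k+1}}\Big)^{d+1}\Big\}\qquad\text{for }r_{k+1}\leq r\leq r_{k},
\]
with $h(0)=0$ and $h(r)=m_{1}$ for $r\geq r_{1}$. By \eqref{e:small}, both formulas that apply at $r_{k}$ give $h(r_{k})=m_{k}$. The function $h$ is continuous and nondecreasing, and $h(r)/r^{d+1}$ is nonincreasing. So $h$ is a gauge, and $h(r)=o(r^{d})$.

By \eqref{e:piece} and \eqref{e:small}, the pieces of generation $k$ whose base points are not in $\Gamma_{k-1}$ have total $\sigma$-measure $\lesssim2^{-k}$. Let $E$ be the set of points of $K$ that lie in only finitely many such pieces. By the Borel--Cantelli lemma, $\sigma(K\setminus E)=0$. We show that $\theta^{h,*}(\sigma,\cdot)\sim1$ on $E$.

Fix $\xi\in E$ and a large $k$. By \eqref{e:Gamma}, $T=\Theta_{k}$ at the base point of the piece of generation $k$ containing $\xi$. So this piece has the form $\cB(b,2r_{k})$, and \eqref{e:piece} gives
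\begin{equation}\label{e:touch}
\sigma(B(\xi,r_{k}))\lesssim m_{k}\lesssim\sigma(B(\xi,5r_{k})).
\end{equation}
In particular, $\theta^{h,*}(\sigma,\xi)\gtrsim1$. It remains to prove that $\sigma(B(\xi,r))\lesssim h(r)$ for $r_{k+1}\leq r\leq r_{k}$. By \eqref{e:touch} and the doubling of $h$, we may assume that $r<r_{k}/6$.

Let $z$ be the base point of the piece of generation $k+1$ containing $\xi$. Then $z\in b+r_{k}G_{k}$ and $|\xi-z|<4\ell(z)$. By \eqref{e:mass} and Lemma \ref{l:limit}, and since $\tau_{k+1}\leq\Theta_{k+1}r$,
\begin{equation}\label{e:last}
\frac{\sigma(B(\xi,r))}{r^{d}}\lesssim\Theta_{k+1}+\frac1r\sup_{B(\xi,2r)}g_{k}.
\end{equation}
If $r\leq\ell(z)$, the supremum is $\lesssim\tau_{k+1}$ by (3) of Lemma \ref{l:cloud}. If $r>\ell(z)$, then $B(\xi,2r)\subseteq B(z,6r)\subseteq B(b,2r_{k})$, and we have two bounds on $B(z,6r)$. By (2) of Lemma \ref{l:cloud} and Lemma \ref{l:shape},
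\[
g_{k}\lesssim\Theta_{k}L_{k}r=r/k .
\]
By \eqref{e:Gamma}, \eqref{e:taylor} and \eqref{e:small},
\[
g_{k}\lesssim\Theta_{k+1}r+M_{k}r^{2}\lesssim\Theta_{k+1}r^{2}/r_{k+1}.
\]
In both cases, \eqref{e:last} gives
\[
\sigma(B(\xi,r))\lesssim r^{d}\min\Big\{\frac1k,\ \Theta_{k+1}\frac{r}{r_{k+1}}\Big\}.
\]
Together with \eqref{e:touch}, this shows that $\sigma(B(\xi,r))\lesssim h(r)$.

Thus $\theta^{h,*}(\sigma,\cdot)\sim1$ on $E$. By Lemma \ref{l:dens}, $\cH^{h}|_{E}$ is comparable to the nonzero measure $\sigma$, and hence to the harmonic measure of $\Omega=\bR^{d+1}\setminus K$. \qed

\end{document}
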